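\documentclass{amsart}
\usepackage[left=3.5cm, right=3.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}

\title[H\"older regularity and non-random fluctuations]{H\"older regularity of the limit shape and non-random fluctuations in first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the limit shape of first passage percolation on $\Z^d$ has a H\"older continuous normal in every dimension $d\ge 2$. We also show that the non-random fluctuations at $x$ are at least a power of $|x|$, while their discrete gradient decays like a power of $|x|$. The exponents depend only on $d$. The results cover all absolutely continuous weight distributions with an exponential moment, as well as Bernoulli weights without a percolation cone. Nothing is assumed about the limit shape.

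The proof combines a counting argument on all scales, which controls nearly optimal paths, with a shear of the environment.
\end{abstract}
\maketitle

\section{Introduction}

In first passage percolation \cite{HW}, the edges of $\Z^d$ carry independent weights $\omega_e\ge0$ with a common law $\nu$. The \emph{passage time} $T(p)$ of a path is its total weight, and $T(x,y)$ is the least passage time of a path from $x$ to $y$. Under the assumptions below, $\E T(0,nx)/n$ converges to the time constant $\mu(x)$, which extends to a norm on $\R^d$. Its unit ball is the limit shape. The \emph{non-random fluctuation}
\[
h(x)=\E T(0,x)-\mu(x)
\]
is nonnegative by subadditivity. One expects that $\mu$ is smooth away from the origin and that $h$ grows like a power of $|x|$, with exponent $1/3$ in the plane.

Alexander \cite{Alex} proved $h(x)\le C|x|^{1/2}\log|x|$. Auffinger, Damron and Hanson \cite{ADH} obtained lower bounds that are conditional on the fluctuation exponent. Nakajima \cite{Nak} gave a constant lower bound, and a bound of order $(\log\log|x|)^{1/d}$ under a hypothesis on the limit shape. In the plane, Ha{\ss}ler \cite{Has} proved $h(x)\ge c\sqrt{\log|x|}$ when the limit shape is not a polygon with few sides, building on Dembin, Elboim and Peled \cite{DEP}. His method gives only a constant for $d\ge3$.

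Regularity results for lattice models have been planar. Auffinger and Damron \cite{AD} proved differentiability at the edge of the percolation cone. Differentiability in all directions was recently announced for Gamma weights \cite{OAI} and for the corner growth model \cite{JRS}. According to \cite{Spe}, an unrefereed draft claims positive, H\"older continuous curvature for $d=2$. We know of no published result that excludes corners for $d\ge3$.

\subsection{Main result}

Let $r=\inf\operatorname{supp}\nu$, and let $p_c$ and $\vec p_c$ be the thresholds of ordinary and oriented bond percolation on $\Z^d$. As in \cite{BK}, the law $\nu$ is \emph{useful} if either $r=0$ and $\nu(\{0\})<p_c$, or $r>0$ and $\nu(\{r\})<\vec p_c$. We make two assumptions.
\begin{gather}
\text{The law $\nu$ is useful and has a finite exponential moment.}\tag{A1}\label{A1}\\
\text{The law $\nu$ has a nonzero absolutely continuous part or at least two atoms.}\tag{A2}\label{A2}
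\end{gather}

\begin{maintheorem}
For every $d\ge2$ there is $\alpha>0$ with the following property. If $\nu$ satisfies \eqref{A1} and \eqref{A2}, then there are $c,C>0$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu$ is differentiable on $\R^d\setminus\{0\}$, and $|\nabla\mu(x)-\nabla\mu(y)|\le C|x-y|^\alpha$ whenever $|x|=|y|=1$;
\item $|h(x+z)-h(x)|\le C|x|^{-\alpha}$ for all $x,z\in\Z^d$ with $x\ne0$ and $|z|=1$;
\item $h(x)\ge c|x|^\alpha$ for all $x\in\Z^d$.
\end{enumerate}
\end{maintheorem}

By (i), the limit shape is never a polytope, so the shape hypothesis of \cite{Has} always holds. By (ii), $\E T(0,(n+1)e_1)-\E T(0,ne_1)=\mu(e_1)+O(n^{-\alpha})$. This is a quantitative form, for large $n$, of the monotonicity conjectured in \cite{HW}. Usefulness cannot be dropped from (iii), since $h$ is bounded along directions inside a percolation cone \cite{Zha}.

\subsection{Idea of the proof}

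All three statements follow from Proposition~\ref{P:stab}: a nearly optimal path is unlikely to bypass a long piece of the geodesic.

To prove this, we lower weights along the geodesic, which keeps it optimal. Done naively, this costs a constant factor in probability per unit of time gained. Part of that cost is recovered from the choice of \emph{where} to lower the weights, provided that different choices give different configurations. We tell them apart by the conditional probability that the geodesic passes through a given point. On each scale, either this probability is steady along the geodesic, and then the choices can be distinguished, or we can make it much larger by passing to a subevent. It starts at an inverse power of the distance and cannot exceed one, so the second case cannot occur on most scales. Related gains from the choice of a location appear in work of Junk and Lacoin on polymers \cite{JL}.

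For (i) and (ii), we cut the environment along a hyperplane and shift one side by one step. This preserves the law and changes the geodesic only locally. The effects of many distant cuts therefore add up, and so one increment of $\E T(0,\cdot)$ controls a macroscopic increment of $\mu$. This is a lattice substitute for the shears that Bakhtin and Dow \cite{BD} use in continuous space. For (iii) we follow the plan of \cite{Has}, which starts from an inequality of Nakajima and a midpoint estimate. As in \cite{DEP}, the latter comes from coalescence and the translation averaging of \cite{BKS}.

\subsection{Outlook}

Our exponent $\alpha$ is very small. We do not reach the conjectured exponents, and we prove neither strict convexity nor a curvature bound. Curvature is the missing input for the power saving in the variance on the lattice reported in \cite{AB}. Assumption \eqref{A2} is used to change weights by one fixed amount, and it is probably unnecessary.

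\subsection{Notation}

We write $|x|$ for the $\ell_1$ norm and $\Lambda(n)=[-n,n]^d\cap\Z^d$. We scale the weights so that $\mu(e_1)=1$. Constants $c,C$ may depend on $d$ and $\nu$, and $n$ is always large.

To break ties, each edge gets an independent uniform label in $[0,1]$. The \emph{geodesic} $\gamma(x,y)$ is the path with the least sum of labels among those of least passage time. Subpaths of geodesics are geodesics. The subpath of $\gamma$ between $a$ and $b$ is $\gamma[a,b]$. A path from $x$ to $y$ is \emph{$B$-optimal} if its passage time is at most $T(x,y)+B$. One path \emph{avoids} another if they share no vertex.

\section{Some auxiliary results}

By \eqref{A2} there are $\delta,p_0>0$ and a Borel set $H$ such that $\nu(H)>0$, $H\cap(H-\delta)=\emptyset$ and
\[
p_0\,\nu(F)\le\nu(F-\delta)\le p_0^{-1}\nu(F)\quad\text{for all Borel }F\subset H .
\]
For two atoms, let $H$ consist of the larger one. Otherwise take a set $D$ of positive Lebesgue measure that is null for the singular part of $\nu$ and on which the density is bounded above and below. Then let $H$ be a piece of $D\cap(D+\delta)$ of positive measure and diameter less than $\delta$.

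An edge is \emph{high} if $\omega_e\in H$ and \emph{low} if $\omega_e\in H-\delta$. In both cases it is a \emph{switch}. Let $\eta_e$ be the indicator that $e$ is low, and let $\mathcal B$ be generated by the labels and the values $\omega_e+\delta\eta_e$. Given $\mathcal B$, the $\eta_e$ are independent, and the odds of a switch being low are at least $p_0$.

\begin{lemma}[typical environments]\label{L:typ}
Let $\lambda=(\log n)^5$. The event $\G_n$ that the following statements hold has probability $1-O(n^{-k})$ for every $k$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every edge in $\Lambda(n^3)$ has weight at most $\lambda$.
\item Every self-avoiding path that starts in $\Lambda(n^3)$ and has $k\ge\lambda$ edges has passage time at least $ck$.
\item $|T(y,y')-\mu(y'-y)|\le\lambda|y-y'|^{1/2}$ for all $y,y'\in\Lambda(n^3)$.
\item Every geodesic in $\Lambda(n^3)$ with at least $\lambda$ edges contains a high edge.
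\end{enumerate}
\end{lemma}

\begin{proof}
We take union bounds. The exponential moment shows that the weights in (a) are even at most $(\log n)^2$. For (b), the probability that some self-avoiding path from the origin has at least $k$ edges and passage time below $ck$ is at most $Ce^{-c'k}$ \cite[Proposition~5.8]{K86}. For (c) we use $0\le h(x)\le C|x|^{1/2}\log(2+|x|)$ from \cite{Alex} and
\[
\P\big(|T(0,x)-\E T(0,x)|\ge t|x|^{1/2}\big)\le Ce^{-ct}\qquad(t\le c|x|^{1/2})
\]
from \cite{K93,Tal}. Distances below $C(\log n)^4$ are covered by the bound on the weights. Finally, for useful $\nu$, the probability that some optimal path from $0$ to $x$ has fewer than $c|x|$ edges with weight in $H$ is at most $Ce^{-c'|x|}$. This is the one-edge case of Jacquet's pattern theorem \cite{Jac}; see also \cite{AV}. It gives (d), because the endpoints of such a geodesic are at distance at least $c(\log n)^3$.
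\end{proof}

On $\G_n$, distance, passage time and number of edges are therefore comparable along geodesics, once they exceed a small power of $n$. We use this without comment.

The next lemma is the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec. Rounding is coordinatewise.

\begin{lemma}[\cite{KL}; see also \cite{HKS}]\label{L:KL}
If $f_1,\dots,f_4:\Z^N\to[0,\infty)$ satisfy
\[
f_1(Y)f_2(Y')\le f_3\big(\lfloor\tfrac{Y+Y'}2\rfloor\big)f_4\big(\lceil\tfrac{Y+Y'}2\rceil\big)\quad\text{for all }Y,Y',
\]
then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$.
\end{lemma}

We will also need that geodesics mostly advance across suitable hyperplanes. Given a linear functional $\ell\le\mu$, call a subpath $\gamma[y,y']$, with $y$ before $y'$, \emph{$L$-slow} if $T(y,y')\ge L$ and $\ell(y'-y)\le T(y,y')/2$. A vertex is $L$-slow if it lies on such a subpath.

\begin{lemma}[few slow vertices]\label{L:slow}
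Let $\mu(x)\le3n$, $\ell(x)\ge\mu(x)-2$ and $\lambda\le L\le n$. On $\G_n$, the geodesic $\gamma(0,x)$ has at most $C\lambda nL^{-1/2}$ vertices that are $L$-slow.
\end{lemma}

\begin{proof}
A minimal cover of the slow vertices by slow subpaths splits into two families of edge-disjoint subpaths. One such family has at most $Cn/L$ members. Consider $T(y,y')-\ell(y'-y)$, which is additive along the geodesic. Its total is at most $C\lambda n^{1/2}$ by (c). On a gap between members it is at least $-\lambda|y-y'|^{1/2}$, so by Cauchy--Schwarz the gaps contribute at least $-C\lambda nL^{-1/2}$. Each member contributes at least half of its passage time. Hence the members have total passage time at most $C\lambda nL^{-1/2}$, and (b) finishes the proof.
\end{proof}

\section{Stability of geodesics}

Let $\gamma=\gamma(u,v)$, and let $\mathcal V=\mathcal V(y,\rho)$ be the event that $\gamma$ meets $y+\Lambda(\rho)$. Let $\mathcal D(y,\rho,B)$ be the event that $\mathcal V$ occurs and some $B$-optimal path avoids the part of $\gamma$ between its first and last visits to $y+\Lambda(2\rho)$.

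\begin{proposition}[stability]\label{P:stab}
For every $\eps>0$ there is $\chi(\eps)\in(0,1)$, depending only on $\eps$ and $d$, such that for large $n$
\[
\P(\mathcal D(y,\rho,B))\le B\rho^{-\chi(\eps)}\,\P(\mathcal V(y,\rho))+n^{-2d}
\]
for all $u,v\in\Lambda(n^2)$, $y\in\Z^d$, $B\ge1$ and powers of two $\rho\in[n^\eps,n^2]$.
\end{proposition}

We may assume $B\le\rho$ and $u\notin y+\Lambda(2\rho)$. On $\G_n$, self-avoiding $B$-optimal paths stay in $\Lambda(n^3)$, so in this section we only allow paths in that box. We also condition on $\mathcal B$ until the last step. Then $\P$ is a product measure on a finite set of configurations $\eta$. All sets of configurations below are subsets of $\mathcal V$.

\subsection{Prefixes and improvements}

For $0\le s\le\rho$, let $Q_s=y+\Lambda(2\rho-s)$. Let $v_s$ be the first vertex of $\gamma$ in $Q_s$, and let $\mathcal E_s$ be the set of edges with an endpoint outside $Q_s$. The \emph{$s$-prefix} of $\eta$ is the pair $(\eta|_{\mathcal E_s},v_s)$. It determines $\gamma[u,v_s]$, which is the best path from $u$ to $v_s$ using edges of $\mathcal E_s$.

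For a set $A$, let $f^A_s(\eta)$ be the probability that resampling the switches outside $\mathcal E_s$ gives a configuration in $A$ with the same $v_s$. This is a function of the prefix. Let $\pi_s$ be the product of the law of $\eta|_{\mathcal E_s}$ and counting measure on $Q_s$. Then $\pi_s$ has mass at most $n^{3d}$, and every function $F$ of the prefix satisfies $\E[F;A]=\int Ff^A_s\,d\pi_s$.

An \emph{interval} is a set $I=(s_1,s_2]\cap\Z\subset(0,\rho]$ whose length $|I|$ is a power of two. Put
\[
\Phi^A_I=\frac1{|I|}\sum_{s\in I}\log f^A_s\le0 .
\]
Call $A$ \emph{$\psi$-thick on $I$} if $\Phi^A_I\ge\psi$ everywhere on $A$. By convexity of the exponential, for any set $U$,
\begin{equation}\label{e:exp}
\E\big[\exp(\Phi^U_I-\Phi^A_I);A\big]\le\P(U),\qquad\E\big[\exp(-\Phi^A_I);A\big]\le n^{3d}.
\end{equation}

\begin{lemma}[pruning]\label{L:prune}
Let $A'\subset A$ with $\P(A')=w\P(A)>0$, and let $I,J$ be intervals. There is $A''\subset A'$ with $\P(A'')\ge\P(A')/2$ on which
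\[
\Phi^{A''}_I\ge\Phi^A_I-4\log(e/w)\quad\text{and}\quad\Phi^{A''}_J\ge\Phi^A_J-4\log(e/w).
\]
\end{lemma}

\begin{proof}
Start from $A'$. As long as some configuration violates one of the two inequalities for the current set, remove it. Let $A(\eta)$ be the current set just before $\eta$ is removed. For fixed $s$, each removal decreases $f_s$ at one prefix, so
\[
\sum_{\eta\text{ removed}}\P(\eta)\log\frac{f^A_s(\eta)}{f^{A(\eta)}_s(\eta)}\le\int\!\!\int_0^{f^{A'}_s}\log\frac{f^A_s}t\,dt\,d\pi_s=\int f^{A'}_s\log\frac{ef^A_s}{f^{A'}_s}\,d\pi_s .
\]
By Jensen's inequality this is at most $\P(A')\log(e/w)$. Average over $s\in I$ and over $s\in J$, and add the two results. Every term is nonnegative, and each removed $\eta$ contributes more than $4\log(e/w)\P(\eta)$. So at most half of the mass is removed.
\end{proof}

The \emph{$I$-edges} are the edges of $\gamma[u,v_{s_2}]$ that are not in $\mathcal E_{s_1}$. They lie on $\gamma[v_{s_1},v_{s_2}]$. Subintervals have fewer such edges, and disjoint intervals have none in common. An \emph{improvement of size $b$ on $I$} turns $b$ high $I$-edges into low ones. It does not change $\gamma$.

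Let $\beta_{A,I}(\eta')$ be the largest size of an improvement on $I$ that produces $\eta'$ from an element of $A$, or $0$ if there is none. This is increasing in $A$ and in $I$. Let $b>0$ and $U=\{\beta_{A,I}\ge b\}$, and suppose that $\eta'$ arises from $\eta\in A$ by an improvement on $I$ of size at least $b$. Then:
\begin{enumerate}[label=(P\arabic*)]
\item For $s\le s_1$, the configurations $\eta$ and $\eta'$ have the same $s$-prefix.
\item For $s\ge s_2$, we have $f^U_s(\eta')\ge f^A_s(\eta)$.
\end{enumerate}
Indeed, for (P2), the same improvement can be applied to every element of $A$ that has the $s$-prefix of $\eta$.

Let $s_0\in[2\lambda,4\lambda)$ be a power of two. Call $A$ \emph{regular on $I$} if, in every configuration of $A$, any $s_0/2$ consecutive edges of $\gamma$ that are all $I$-edges include a high one. Regularity passes to subsets and subintervals, and it survives improvements on an interval disjoint from $I$.

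\subsection{Large improvements are cheap}

For an exponent $q\ge1$, put $S(A,I)=\E[\beta_{A,I}^q]$.

\begin{proposition}\label{P:main}
For every $\theta\in(0,1/4]$ there are $q$ and $K_*$, depending only on $\theta$, such that the following holds with $c_0=p_0s_0^{-3/2}K_*^{-1/2}$. If $|I|\ge s_0$ and $A$ is regular and $\psi$-thick on $I$, then
\begin{equation}\label{e:H}
S(A,I)\ge c_0|I|^{1/2}e^{\theta\psi}\,\P(A).
\end{equation}
\end{proposition}

We prove this by induction on $|I|$. The next lemma contains the gain from the choice of a location. It says that unless $S(A,I)$ is already large, improvements of moderate size must contribute.

\begin{lemma}\label{L:search}
For every $M\ge1$ there are a power of two $K$ and a number $R$, depending only on $M$ and $\theta$, with the following property. Split $I$ into consecutive equal intervals $I_1,\dots,I_K$, and assume that \eqref{e:H} holds for all regular thick sets on each of them. Let $A\neq\emptyset$ be regular and $\psi$-thick on $I$, and let $\Sigma=c_0|I|^{1/2}e^{\theta\psi}\P(A)$. Suppose that $b>0$ and
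\[
S(A,I)\le M\Sigma,\qquad\P(\beta_{A,I}\ge b)\le e^{-R}\P(A).
\]
Then there are $j<K$ and a set $A'\subset A$ that is $(\psi-R)$-thick on $I_K$ such that
\[
\E\big[\beta_{A',I_j}^q;\ \beta_{A',I_j}<b\big]\ge\Sigma/K .
\]
\end{lemma}

\begin{proof}
Define $\Delta$ by $e^{\theta\Delta}=100MK^3$, and put $W=1+\theta\Delta$ and $R=(K+1)\Delta+4\log(eK)$. We take $K$ large in terms of $M$. Let $X_j=\Phi^A_{I_j}-\psi$, so that $\sum_jX_j\ge0$ on $A$.

Suppose that $X_j\ge t$ on a subset of $A$ of probability $w\P(A)$. Prune this subset with the intervals $I_j$ and $I_K$, and apply \eqref{e:H} on $I_j$ to the resulting set $A''$. Since $\theta\le1/4$,
\begin{equation}\label{e:slot}
S(A'',I_j)\ge\frac{w^2e^{\theta t}}{2e\sqrt K}\,\Sigma .
\end{equation}
Taking $t=\Delta$ and using $S(A,I)\le M\Sigma$, we get $\P(X_j\ge\Delta\mid A)<1/(4K)$.

Let $U=\{\beta_{A,I}\ge b\}$. Let $G$ be the subset of $A$ on which, for every $j$,
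\[
X_j<\Delta\quad\text{and}\quad\Phi^U_{I_j}<\Phi^A_{I_j}-(K+1)\Delta .
\]
By \eqref{e:exp} and Markov's inequality, $\P(G)\ge\P(A)/2$. On $G$ we also have $X_j>-K\Delta$. Hence, on $G$ and for every $j$,
\begin{equation}\label{e:sep}
\Phi^U_{I_j}<\psi-K\Delta<\Phi^A_{I_j}.
\end{equation}

\textbf{Claim:} No configuration lies in more than two of the sets $\{\beta_{G,I_j}\ge b\}$.

Otherwise some $\eta'$ arises from $\eta^1\in G$ on $I_i$ and from $\eta^2\in G$ on $I_j$, by improvements of size at least $b$, with $j\ge i+2$. For $s\in I_{i+1}$, properties (P1) and (P2) give $f^U_s(\eta^2)=f^U_s(\eta')\ge f^A_s(\eta^1)$. Thus $\Phi^U_{I_{i+1}}(\eta^2)\ge\Phi^A_{I_{i+1}}(\eta^1)$, which contradicts \eqref{e:sep} and proves the claim.

At every point of $G$, at least $K/W$ of the $X_j$ are at least $-1/\theta$, since their sum is nonnegative and each is below $\Delta$. Let $G_j=G\cap\{X_j\ge-1/\theta\}$ and $w_j=\P(G_j)/\P(A)$. Keep only the indices $j<K$ with $w_j\ge1/K$. For these,
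\[
\sum_jw_j\ge\tfrac12(K/W-1)-1\ge\frac K{5W},\qquad\text{so}\qquad\sum_jw_j^2\ge\frac K{25W^2}.
\]
Prune $G_j$ as above to obtain $A_j$. By \eqref{e:sep}, $A_j$ is $(\psi-R)$-thick on $I_K$. By \eqref{e:slot},
\[
\sum_jS(A_j,I_j)\ge\frac{\sqrt K}{50e^2W^2}\,\Sigma\ge3M\Sigma,
\]
because $W$ is logarithmic in $K$. By the claim, the parts with $\beta_{A_j,I_j}\ge b$ contribute at most $2S(A,I)\le2M\Sigma$ to this sum. The remaining parts contribute at least $\Sigma$, and we can take $A'=A_j$ for some $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
Let $K_1,R_1$ be given by Lemma~\ref{L:search} for $M=1$. Put
\[
\kappa_1=K_1^{-1/2}e^{-\theta R_1},\qquad\kappa_2=e^{-R_1}/(2K_1).
\]
Let $K_2,R_2$ be given by the lemma for $M=1/(\kappa_1\kappa_2)$, and let $K_*=K_1K_2$. None of these depends on $q$, so we can choose $q$ with
\[
2^{-q}\le\min\{\kappa_1/(2K_1),\ \kappa_2e^{-R_2}\},\qquad(5/4)^q\ge K_2/(\kappa_1\kappa_2).
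\]

Suppose first that $s_0\le|I|<K_*s_0$, where $I=(s_1,s_2]$. The $s_0/2$ edges of $\gamma$ that follow $v_{s_1+s_0/2}$ are $I$-edges. Make the first high one among them low. This map is at most $s_0$-to-one on $A$, since it preserves $\gamma$. Hence $S(A,I)\ge p_0\P(A)/s_0$. This gives \eqref{e:H}, as $\psi\le0$ for nonempty $A$.

Now let $|I|\ge K_*s_0$, and assume \eqref{e:H} for all shorter intervals of length at least $s_0$. Put $\sigma^q=c_0|I|^{1/2}e^{\theta\psi}$, and suppose that $S(A,I)<\sigma^q\P(A)$. By Markov's inequality, Lemma~\ref{L:search} applies with $M=1$ and $b=\sigma e^{R_1/q}$. It gives $j<K_1$ and $A'$.

Write $J=I_{K_1}$ and $U_t=\{\beta_{A',I_j}\ge t\}$ for $t>0$. Each $U_t$ is regular on $J$, and it is $(\psi-R_1)$-thick on $J$ by (P2). Composing improvements gives
\begin{equation}\label{e:comp}
\beta_{A,I}\ge t+\beta_{U_t,J}\quad\text{wherever }\beta_{U_t,J}>0 .
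\end{equation}
In particular $S(U_t,J)<\sigma^q\P(A)$. So the induction hypothesis on $J$ yields $\P(U_1)\le\P(A)/\kappa_1$. With $U=U_{\sigma/2}$, the conclusion of Lemma~\ref{L:search} implies
\[
\sigma^q\P(A)/K_1\le(\sigma/2)^q\,\P(U_1)+e^{R_1}\sigma^q\,\P(U).
\]
Therefore $\P(U)\ge\kappa_2\P(A)$.

We apply Lemma~\ref{L:search} again, now to $U$ on $J$, with $b=2\sigma$ and
\[
\Sigma=\kappa_1\sigma^q\P(U)\ge\kappa_1\kappa_2\sigma^q\P(A).
\]
Its hypotheses hold with $M=1/(\kappa_1\kappa_2)$, because $S(U,J)<\sigma^q\P(A)$ and
\[
\P(\beta_{U,J}\ge2\sigma)\le2^{-q}\P(A)\le e^{-R_2}\P(U).
\]
We obtain a function $\beta\le\beta_{U,J}$ with $\E[\beta^q;\beta<2\sigma]\ge\Sigma/K_2$. Where $0<\beta<2\sigma$, inequality \eqref{e:comp} gives $\beta_{A,I}\ge\sigma/2+\beta\ge\frac54\beta$. Hence
\[
S(A,I)\ge(5/4)^q\,\Sigma/K_2\ge\sigma^q\P(A),
\]
a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{P:stab}}

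Let $I=(0,\rho]$ and $\theta=\min\{1/4,\eps/(56d)\}$. Suppose that $A$ is regular on $I$ and $\P(A)\ge n^{-3d}$. By \eqref{e:exp}, we have $\Phi^A_I\ge-\log(2n^{6d})$ on at least half of $A$. By Lemma~\ref{L:prune}, a subset of probability at least $\P(A)/4$ is $(-7d\log n)$-thick. Proposition~\ref{P:main} then gives, for large $n$,
\begin{equation}\label{e:lower}
S(A,I)\ge\rho^{1/4}\,\P(A).
\end{equation}

We compare this with an upper bound. Let $\gamma_0,\dots,\gamma_N$ be the vertices of $\gamma$, and let $\gamma^\circ=\gamma[v_0,v_\rho]$. A \emph{detour} from $\gamma_i$ to $\gamma_j$, where $i<j$, is a path $p$ between them that uses no edge of $\gamma$. Its \emph{excess} is $T(p)-T(\gamma[\gamma_i,\gamma_j])$. Let $g\ge0$ be the least excess of a detour with $\gamma^\circ\subset\gamma[\gamma_i,\gamma_j]$. A path from $u$ to $v$ that avoids $\gamma^\circ$ contains such a detour, so $g\le B$ on $\mathcal D(y,\rho,B)$. An improvement of size $b$ on $I$ increases $g$ by $b\delta$.

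For integers $b\ge0$, let $G(b)$ be the conditional probability that $g\ge b\delta$, given the path $\gamma$ and the switches off $\gamma$. We show that $G$ is log-concave. Fix the path and the switches off it, and let $Y_i$ count the low edges among its first $i$ edges. The path is the geodesic exactly when it beats every detour, with ties decided by the labels. This is a system of inequalities $Y_j-Y_i\ge a_{ij}$ with integer $a_{ij}$. The event $g\ge b\delta$ adds inequalities $Y_j-Y_i\ge a'_{ij}+b$ with integer $a'_{ij}$. The conditions $0\le Y_i-Y_{i-1}\le1$, with upper bound $0$ at edges that are not switches, are also integer bounds on differences.

Rounding all coordinates down, or all of them up, preserves integer bounds on differences. So if $Y$ satisfies the system for $b-1$ and $Y'$ satisfies it for $b+1$, then both rounded midpoints satisfy it for $b$. These midpoints add up to $Y+Y'$, and the logarithm of the probability of $Y$ is affine in $Y$. Lemma~\ref{L:KL} now gives $G(b-1)G(b+1)\le G(b)^2$. Since $G(0)=1$, it follows that $G(kb)\le G(b)^k$.

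Let $B'=\lfloor B/\delta\rfloor+1$ and $\zeta=B\rho^{-1/(5q)}$. We may assume $\zeta<1$. Let $A^*=\{G(B')\le1-\zeta\}$, so that
\[
\P(\mathcal V,\ g\le B)\le\zeta\,\P(\mathcal V)+\P(A^*).
\]
Improvements preserve $A^*$. Hence $\{\beta_{A^*,I}\ge b\}\subset A^*\cap\{g\ge b\delta\}$ for $b\ge 1$, and
\[
S(A^*,I)\le C_q(B'/\zeta)^q\,\P(A^*)\le C\rho^{1/5}\,\P(A^*).
\]
By \eqref{e:lower}, $A^*$ cannot have a regular subset of probability at least $\max\{n^{-3d},\P(A^*)/2\}$. Thus $\P(A^*)$ is at most $2n^{-3d}$ plus twice the probability of the irregular configurations. We now average over $\mathcal B$. By Lemma~\ref{L:typ}(d), irregular configurations only occur outside $\G_n$. This proves the proposition with $\chi(\eps)=1/(5q)$.\qed

\medskip
We will use the proposition through the following observation. Let $R$ be at least a power of $n$, and let $\rho$ be the largest power of two below $R/(13d)$.
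\begin{enumerate}[label=($*$)]
\item On $\G_n$, if a $B$-optimal path avoids a subpath $p$ of $\gamma$ with $T(p)\ge R$, then $\mathcal D(y,\rho,B)$ occurs for some $y\in\rho\Z^d$ such that $y+\Lambda(\rho)$ meets $p$.
\end{enumerate}
To see this, take a vertex of $p$ at passage time at least $R/3$ from both of its ends, and let $y+\Lambda(\rho)$ contain this vertex. All of $y+\Lambda(2\rho)$ is within passage time $4d\rho<R/3$ of it. So $\gamma$ visits that box only during $p$.

\section{Proof of main result}

\subsection{Shifting the environment}

Write $\bar T(x)=\E T(0,x)$. Let $m=\lfloor n^{1/4}\rfloor$ and $k=\lfloor n/(2m)\rfloor$.

\begin{proposition}\label{P:shift}
There is $\alpha_1>0$, depending only on $d$, such that for large $n$ and all $x,z\in\Z^d$ with $n\le\mu(x)\le2n$ and $|z|=1$,
\[
\bar T(x+kz)-\bar T(x)\le k\big(\bar T(x+z)-\bar T(x)\big)+kn^{-\alpha_1}.
\]
\end{proposition}

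\begin{proof}
Choose a linear functional $\ell\le\mu$ with $\ell(x)=\mu(x)$, and call $\ell(y)$ the \emph{level} of $y$. An edge changes the level by at most $1$. Put
\[
R=n^{1/8},\qquad\chi=\chi(1/9),\qquad L=R^{\chi/3}.
\]
Let $\mathcal T$ consist of the $km$ integers that follow $\lfloor n/4\rfloor$, and let $\tilde\omega$ be an independent copy of $\omega$.

\emph{Cuts.} For $t\in\mathcal T$ we define an environment $\omega^t$. Edges inside $\{\ell<t-1\}$ keep their weights. The weight of an edge $e$ inside $\{\ell>t+1\}$ moves to $e+z$. All remaining edges receive their weights from $\tilde\omega$. Their endpoints have levels within $3$ of $t$.

Let $\mathcal S=\{t_1<\dots<t_k\}$ be a residue class of $\mathcal T$ modulo $m$. We define $\omega^{\mathcal S}$ by making all of these cuts. The weights inside $\{t_i+1<\ell<t_{i+1}-1\}$ move by $iz$, where $t_0=-\infty$ and $t_{k+1}=\infty$. A remaining edge $e$ at the $i$-th cut receives the weight $\tilde\omega_{e-(i-1)z}$. Thus, within $m/2$ levels of $t_i$, the environment $\omega^{t_i}$ agrees with $\omega^{\mathcal S}$ translated by $-(i-1)z$.

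All these environments have the law of $\omega$, and we give them fresh labels. Let $\G$ be the event that $\G_n$ holds for all of them and for $\omega$. Write $T=T(0,x)$ and $\gamma=\gamma(0,x)$. Let $T^t$ and $\gamma^t$ be the passage time and geodesic from $0$ to $x+z$ in $\omega^t$. Let $T^{\mathcal S}$ be the passage time from $0$ to $x+kz$ in $\omega^{\mathcal S}$.

Let $w$ and $w'$ be the first vertices of level at least $t$ on $\gamma$ and $\gamma^t$. Call a vertex of $\gamma$ \emph{unstable} if some $L^2$-optimal path avoids a subpath of $\gamma$ that has passage time at least $R/2$ and lies within passage time $2R$ of that vertex. Call $t$ \emph{good} if $w$ is neither unstable nor $L$-slow, and $w'$ is not $L$-slow for $\gamma^t$. Otherwise $t$ is \emph{bad}.

\medskip
\textbf{Claim 1:} On $\G$, for good $t$, there are vertices $a,b\in\gamma$ with the following properties. The subpath $\gamma[a,b]$ contains every vertex of $\gamma$ with level within $3$ of $t$. There is a path from $a$ to $b+z$ whose $\omega^t$-weight is at most $T(a,b)+T^t-T$. Both paths stay within $CR$ levels of $t$.

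The \emph{left} and \emph{right parts} of $\gamma^t$ consist of the vertices at passage time at least $L$ before and after $w'$. Since $w'$ is not slow, their levels are at most $t+1-L/2$ and at least $t+L/2$, respectively. Translate the right part by $-z$, and join it to the left part by a path of at most $CL$ edges. This gives a path $p$ from $0$ to $x$ with $T(p)\le T^t+C\lambda L$. The same construction for $\gamma$, in the other direction, shows $T^t\le T+C\lambda L$. So $p$ is $L^2$-optimal.

As $w$ is not unstable, $p$ meets $\gamma$ at vertices $a$ before $w$ and $b$ after $w$ with $T(a,w),T(w,b)\in[R,2R]$. As $w$ is not slow, all vertices of $\gamma$ up to $a$ have level at most $t+1-R/2$, and all vertices from $b$ on have level at least $t+R/2$. The joining path stays within $CL$ levels of $t$. Hence $a$ lies on the left part of $\gamma^t$, and $b+z$ lies on its right part.

The pieces of $\gamma^t$ before $a$ and after $b+z$ carry original weights. They therefore cost at least $T(0,a)$ and $T(b,x)$. So $\gamma^t[a,b+z]$ costs at most $T(a,b)+T^t-T\le5R$, and it has at most $CR$ edges. This proves Claim~1.

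\medskip
Let $N_t$ be the total number of vertices of $\gamma$ and $\gamma^t$ with level within $3$ of $t$.

\medskip
\textbf{Claim 2:} On $\G$,
\begin{equation}\label{e:add}
T^{\mathcal S}\le T+\sum_{t\in\mathcal S}(T^t-T)+C\lambda\sum_{t\in\mathcal S\text{ bad}}N_t .
\end{equation}

Move each vertex $y$ of $\gamma$ to $y+\#\{i:t_i<\ell(y)\}z$. Edges away from the cuts keep their weights in $\omega^{\mathcal S}$. For good $t_i$, replace $\gamma[a,b]$ by the path from Claim~1, translated by $(i-1)z$. These replacements do not interfere with each other or with other cuts, because $CR<m/2$. Near a bad cut, the images of neighbouring vertices are at distance at most $2$, and we join them at cost at most $2\lambda$. This proves \eqref{e:add} with the first sum restricted to good $t$. Moving $\gamma^t$ back in the same way shows $T\le T^t+C\lambda N_t$ for every $t$. So the bad terms can be added to that sum, and Claim~2 follows.

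\medskip
\textbf{Claim 3:} $\E\big[\sum_{t\in\mathcal T\text{ bad}}N_t;\ \G\big]\le C\lambda nL^{-1/8}$.

We apply $(*)$ with $R/2$ in place of $R$. On $\G$, each event $\mathcal D(y,\rho,L^2)$ accounts for at most $CR$ unstable vertices, and $\gamma$ meets at most $Cn/R$ of the boxes $y+\Lambda(\rho)$. By Proposition~\ref{P:stab}, the expected number of unstable vertices on $\G$ is at most $CnL^2R^{-\chi}=Cn/L$. Each vertex equals $w$ for at most one $t$, and the law of $\gamma^t$ and its weights does not depend on $t$. Together with Lemma~\ref{L:slow}, this bounds the expected number of bad $t$ on $\G$ by $C\lambda nL^{-1/2}$.

Let $L_0=L^{1/4}$. If a geodesic has a vertex within $3$ levels of $t$ that is not $L_0$-slow, then it has at most $CL_0$ vertices within $3$ levels of $t$. So $N_t$ is at most $CL_0$ plus the number of $L_0$-slow vertices that it counts. By Lemma~\ref{L:slow} again, the expectation in Claim~3 is at most $C\lambda n(L_0L^{-1/2}+L_0^{-1/2})$, as required.

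\medskip
By Claim~3, for one of the $m$ classes $\mathcal S$ the last term of \eqref{e:add} has expectation at most $C\lambda^2kL^{-1/8}$ on $\G$. The complement of $\G$ contributes $o(1)$ to the other terms, by Cauchy--Schwarz. Since $\E T^{\mathcal S}=\bar T(x+kz)$ and $\E T^t=\bar T(x+z)$, the proposition follows with $\alpha_1=\chi/200$.
\end{proof}

\subsection{Proof of (i) and (ii)}

Let $n+1\le\mu(x)\le2n-1$ and $|z|=1$. Apply Proposition~\ref{P:shift} to $(x,z)$ and to $(x+z,-z)$. By Alexander's bound, replacing $\bar T$ by $\mu$ on the left-hand sides costs $O(n^{1/2}\log n)=o(kn^{-\alpha_1})$. Hence
\begin{equation}\label{e:sand}
\frac{\mu(x+kz)-\mu(x)}k-Cn^{-\alpha_1}\le\bar T(x+z)-\bar T(x)\le\frac{\mu(x)-\mu(x-kz)}k+Cn^{-\alpha_1}.
\end{equation}
By convexity, $\mu(x+z)-\mu(x)$ is at most the first difference quotient in \eqref{e:sand} and at least the second. This proves (ii).

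Comparing the two ends of \eqref{e:sand} gives $\mu(x+kz)+\mu(x-kz)-2\mu(x)\le Ckn^{-\alpha_1}$. Now let $\xi\in\R^d$ satisfy $\mu(\xi)=3/2$, and let $x$ be a lattice point nearest to $n\xi$. Dividing by $n$ yields
\[
\mu(\xi+rz)+\mu(\xi-rz)-2\mu(\xi)\le Cr^{1+4\alpha_1}
\]
for $r=k/n$, which is of order $n^{-1/4}$. The left side increases with $r$, so the bound holds for all $r>0$, uniformly in $\xi$.

Let $\ell$ be a subgradient of $\mu$ at $\xi$. The function $y\mapsto(\mu-\ell)(\xi+y)$ is convex and nonnegative, and we have just bounded it on the coordinate axes. Therefore
\[
0\le(\mu-\ell)(\xi+y)\le C|y|^{1+4\alpha_1}\quad\text{for all }y\in\R^d .
\]
In particular, $\mu$ is differentiable at $\xi$. Let $\ell'$ be the derivative at a point $\xi'$ with $|\xi'-\xi|=r$. For $|y|\le r$,
\[
(\ell'-\ell)(y)\le(\ell'-\ell)(\xi'+y)\le(\mu-\ell)(\xi'+y)\le Cr^{1+4\alpha_1}.
\]
So $|\ell'-\ell|\le Cr^{4\alpha_1}$, and (i) follows by homogeneity.

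\subsection{Proof of (iii)}

Let $n=|x|$ be large, and let $\gamma=\gamma(-x,x)$. Nakajima's inequality \cite{Nak} follows from $\E T(-x,x)\ge2\mu(x)$ and reads
\begin{equation}\label{e:nak}
2h(x)\ge\E X,\qquad X=T(-x,0)+T(0,x)-T(-x,x)\ge0 .
\end{equation}
Put $\chi_1=\chi(1/2)$, $M=n^{\chi_1/2}$ and $r=\lfloor M^{1/2}\rfloor$.

\medskip
\textbf{Claim 4:} The probability that $\gamma$ meets $\Lambda(r)$ tends to zero.

Let $z\in\Lambda(M)$ and $\gamma^z=\gamma(-x+z,x+z)$. On $\G_n$, joining the ends of $\gamma^z$ to $-x$ and $x$ by geodesics gives a $CM$-optimal path $p$. Suppose that $\gamma^z$ has a vertex $w\in z+\Lambda(r)$ that is not on $\gamma$. Two geodesics have connected intersection. So one of the two pieces into which $w$ splits $\gamma^z$ avoids $\gamma$; say it is the first piece.

If $y$ lies on both $p$ and $\gamma$, then $p$ reaches $y$ at a time between $T(-x,y)$ and $T(-x,y)+CM$. The path $p$ enters $\gamma^z$ by time $CM$ and reaches $w$ after time $0.9\mu(x)$. It therefore avoids the subpath of $\gamma$ on which $\mu(x)/4\le T(-x,\cdot)\le\mu(x)/2$. By $(*)$ and Proposition~\ref{P:stab}, applied to a bounded number of boxes, this has probability at most $CMn^{-\chi_1}$. By translation invariance,
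\[
\P\big(\gamma\text{ meets }z+\Lambda(r)\big)\ge\P\big(\gamma\text{ meets }\Lambda(r)\big)-Cn^{-\chi_1/2}.
\]
Average over the $z\in r\Z^d\cap\Lambda(M)$, of which there are at least $(M/r)^d$. On $\G_n$, the vertices of $\gamma$ in $\Lambda(2M)$ lie on a subpath with at most $CM$ edges. So $\gamma$ meets at most $CM/r$ of the boxes $z+\Lambda(r)$. Claim~4 follows, as $d\ge2$.

\medskip
Put $\chi_2=\chi(\chi_1/5)$ and $B=r^{\chi_2/2}$.

\medskip
\textbf{Claim 5:} The probability that $\gamma$ misses $\Lambda(r)$ and $X\le B$ tends to zero.

Assume this event and $\G_n$. Let $a$ be the last vertex of $\gamma(-x,0)$ on $\gamma$, and let $b$ be the first vertex of $\gamma(0,x)$ on $\gamma$. Put $D=\max\{|a|,|b|\}\in[r,Cn]$. Since $X\le B$,
\[
T(-x,b)-T(-x,a)\ge T(a,0)+T(0,b)-B\ge cD .
\]
So $b$ comes after $a$ on $\gamma$. Follow $\gamma$ to $a$, then the geodesics to $0$ and to $b$, and then $\gamma$ again. This path is $B$-optimal and avoids the interior of $\gamma[a,b]$. That interior has passage time at least $cD/2$ and lies in $\Lambda(CD)$. For each dyadic range of $D$, observation $(*)$ leaves a bounded number of boxes. Proposition~\ref{P:stab} thus bounds the probability by $CBr^{-\chi_2}+o(1)$, which proves Claim~5.

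\medskip
By the two claims, $X>B$ with probability at least $1/2$. So \eqref{e:nak} gives $h(x)\ge B/4$ for large $|x|$. For each of the finitely many remaining $x\ne0$, subadditivity gives $h(x)\ge h(jx)/j>0$ for large $j$. This proves (iii), and the Main Theorem holds with $\alpha=\min\{\alpha_1,\chi_1\chi_2/8\}$.\qed

\end{document}
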